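\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\exend}{\hfill$\bigcirc$}

\begin{document}

\title{Boltzmann's Hypothesis\\ for Uniformly Mixing States of a Classical Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
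\maketitle

\begin{abstract}
Boltzmann's hypothesis asserts that the sufficiently regular stationary states of an infinite system of interacting particles are the states of thermal equilibrium. We prove it for states with uniformly decaying correlations. The particles move in $\R^d$, $d\geq 2$, and interact through any non-zero smooth radial pair potential of finite range. We show that a translation-invariant stationary state is a Gibbs state, provided that it satisfies uniform moment bounds, is non-degenerate, and is uniformly mixing in space at a rate $|y|^{-\gamma}$ with $\gamma>1$. The state is not assumed to have a Gibbsian form or Maxwellian velocities, the density need not be small, and the dynamics has no noise. As an application, we classify the non-degenerate stationary solutions of the BBGKY hierarchy that satisfy Bogoliubov's cluster condition uniformly in the velocities. The proof uses the fastest particles of the gas as weak probes of the remaining ones.

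{\footnotesize\tableofcontents}
\end{abstract}

\section{Introduction}

A classical gas of infinite extent is a configuration of point particles in $\R^d$ moving according to Newton's equations. Its homogeneous macroscopic states are translation-invariant probability measures on the space of configurations. Among them, the Gibbs states, labelled by an activity, a temperature and a drift velocity, do not change in time. Statistical mechanics takes it for granted that, degenerate examples aside, every stationary state is a mixture of these. This assertion is known as \emph{Boltzmann's hypothesis}, or the ergodic hypothesis for infinite systems. It is a main obstacle to deriving the Euler equations from mechanics; see~\cite{Spo91,OVY93,NY03}.

Some restriction on the state is unavoidable. For instance, particles that are at rest and out of each other's range stay so forever. Two kinds of restriction have been proposed. One, suited to hydrodynamic limits, is that the entropy per unit volume be finite. The other goes back to Bogoliubov~\cite{Bog46}, who singled out the physical solutions of the BBGKY hierarchy by requiring distant groups of particles to be nearly independent. The second leads to a natural problem: do stationarity and the decay of spatial correlations force a state to be thermal?

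The rigorous results known to us for interacting Newtonian particles assume a substantial part of the answer, or else modify the dynamics. Following Morrey~\cite{Mor55}, one may suppose that the velocities are independent and Maxwellian and then identify the distribution of the positions; see Gallavotti and Verboven~\cite{GV75} and Genovese and Simonella~\cite{GS12}. Olla, Varadhan and Yau~\cite{OVY93} need only that the velocities be uncorrelated, and they obtain this by adding a weak noise (see also~\cite{FFL94,LO96}). Gurevich and Suhov~\cite{GS76} start from a state that is Gibbsian for some unknown potential involving a bounded number of bodies. They prove that this potential is a combination of particle number, momentum and energy. Gurevich~\cite{Gur89,Gur92} later treated potentials of more general form, by way of the additive integrals of motion. Aizenman, Gallavotti, Goldstein and Lebowitz~\cite{AGGL76}, after the quantum result of~\cite{HKT74}, derive the equilibrium (KMS) condition from stability under local perturbations of the dynamics, together with clustering in time. The implication from spatial clustering to equilibrium is discussed for a weakly interacting Bose gas in~\cite{Pro11}.

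We answer the question affirmatively when the decay of correlations is uniform. Let $d\geq2$, and let the pair potential be smooth, radial, of finite range and not identically zero. We prove that a translation-invariant stationary state is a Gibbs state if it has the following three properties (Theorem~\ref{thm:main}).
\begin{itemize}
\item It is \emph{tempered}: the number and the speeds of the particles in a unit ball have bounded moments, also when the gas is viewed from a particle of prescribed velocity.
\item It is \emph{uniformly mixing}: two balls at distance $R$ are independent up to an error $O(R^{-\gamma})$ with $\gamma>1$, also when the gas is viewed from such a particle. The usual $\varphi$-mixing condition at this rate is enough (Proposition~\ref{prop:phi}).
\item It is \emph{non-degenerate}: the pair correlation of the positions is absolutely continuous, and the velocity distribution does not decay faster than every Gaussian.
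\end{itemize}
The correlations need not be integrable, and nothing is assumed about the density or about the dependence between nearby particles. As a consequence, the Maxwellian ansatz can be dropped from the classification of the clustering solutions of the stationary BBGKY hierarchy (Corollary~\ref{cor:bbgky}). In contrast with~\cite{GS76,Gur92}, we assume no Gibbsian structure. On the other hand, those papers do not rely on mixing, so their results are not contained in ours. We do not settle the finite-entropy form of the hypothesis.

The mechanism is simple to describe. A particle of large speed $|v|$ travels almost on a straight line, and gives a kick of order $1/|v|$ to each particle that it passes. By mixing, the gas far ahead of it is in the stationary state, and so is the gas far behind it. The effect of the kicks must therefore be cancelled by something. Now, a fast particle that has lost an energy $\Delta$ came from a population that is rarer by a factor close to $\ee^{-\beta\Delta}$, where $\beta$ is the decay exponent of the energy distribution. Equating these two first-order effects yields an instance of the KMS condition at inverse temperature $\beta$ (Proposition~\ref{prop:second}). In this sense, the gas supplies by itself the perturbations that are imposed from outside in~\cite{AGGL76}. The use of fast particles to measure line integrals of a potential is borrowed from inverse scattering theory~\cite{EW95,Nov99}. Our way of selecting them adapts a device of Patterson~\cite{Pat76}.

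Section~\ref{sec:background} fixes the setting and the three hypotheses. In Section~\ref{sec:fast}, we study the gas as seen from a fast particle. The main theorem is proved in Section~\ref{sec:states}, which also contains the application to the BBGKY hierarchy and examples showing the role of the hypotheses.

\section{Background}
\label{sec:background}

\subsection{Configurations, Observables, and Stationary States}

We write $B_r(y)$ for the closed ball of radius $r$ around $y$, and we set $B_r=B_r(0)$ and $\jb{x}=(1+|x|^2)^{1/2}$. Throughout, $d\geq2$, and the pair potential $V\in C^\infty(\R^d)$ is radial, supported in $B_{r_0}$, and not identically zero. No sign or stability condition is imposed.

A \emph{configuration} $\omega$ is an unordered family of particles $x_j=(q_j,v_j)\in\R^d\times\R^d$, with finitely many positions $q_j$ in each bounded set. The particles located in $\Lambda$ form the configuration $\omega_\Lambda$. The translation $\theta_y$ replaces each $q_j$ by $q_j-y$. The equations of motion are
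\begin{equation}\label{eq:newton}
\dot q_j=v_j,\qquad \dot v_j=-\sum_{l\neq j}\nabla V(q_j-q_l).
\end{equation}

We measure the size of a configuration in a bounded set $\Lambda$ by
\[
K_\Lambda(\omega)=\prod_{q_j\in\Lambda}(2+|v_j|).
\]
This dominates both the sum of the speeds and $2^N$, where $N$ is the number of particles in $\Lambda$. A measurable function $A$ of $\omega$ is \emph{local}, with \emph{base} $\Lambda$, if it depends only on $\omega_\Lambda$. It is \emph{moderate} if in addition $|A|\leq CK_\Lambda^t$ for some $C$ and $t$. Let $\cA$ be the set of local functions that are smooth on $n$-particle configurations for every $n$, and whose partial derivatives of each order $k\geq0$ are bounded by $C_kK_\Lambda^{t_k}$. This is an algebra. It is preserved by the translations $A\mapsto A_y=A\circ\theta_y$ and by the Liouville operator
\[
LA=\sum_j v_j\cdot\partial_{q_j}A-\sum_{j\neq l}\nabla V(q_j-q_l)\cdot\partial_{v_j}A .
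\]

By a \emph{state} we mean a translation-invariant probability measure $\nu$ on configurations, of positive density, under which each $K_\Lambda$ has finite moments of all orders. We abbreviate $\bar A=A-\nu(A)$. A state is \emph{stationary} if
\begin{equation}\label{eq:stationary}
\nu(LA)=0\qquad\text{for every }A\in\cA .
\end{equation}
This definition does not require an existence or uniqueness theorem for~\eqref{eq:newton}. It does cover invariance under the dynamics. Suppose that there is a random solution $(\omega_s)_{0\leq s\leq1}$ with law $\nu$ at each time, in which only finitely many particles visit any bounded set. Then~\eqref{eq:stationary} follows by taking expectations in $A(\omega_1)-A(\omega_0)=\int_0^1LA(\omega_s)\,\dd s$.

A \emph{boost} adds the same vector $w$ to all velocities. It preserves $\cA$, because it changes $K_\Lambda$ by at most a power. It also takes stationary states to stationary states. Indeed, it changes $L$ by a multiple of $w\cdot\sum_j\partial_{q_j}$, and $\nu(\sum_j\partial_{q_j}A)=0$ by translation invariance.

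\subsection{Palm Measures and Gibbs States}

The intensity of a state $\nu$ has the form $\dd q\,\rho(\dd v)$, where $\rho$ is a finite non-zero measure. The \emph{mean velocity} is $u=\int v\,\rho(\dd v)/\rho(\R^d)$. The \emph{reduced Palm measure} $\nu_v$ is the distribution of the other particles, given a particle with velocity $v$ at the origin. It is defined for $\rho$-almost every $v$ by the Campbell formula
\begin{equation}\label{eq:campbell}
\nu\Big(\sum_j G\big(q_j,v_j,\theta_{q_j}(\omega\setminus x_j)\big)\Big)=\int\dd q\int\rho(\dd v)\,\nu_v\big(G(q,v,\cdot)\big).
\end{equation}
We set $\hat\nu(\dd v,\dd\omega)=\rho(\dd v)\,\nu_v(\dd\omega)$.

The potential energy of a particle at the origin is $W(\omega)=\sum_jV(q_j)$. Note that $\ee^{t|W|}$ is moderate for every $t$. We say that $\nu$ is a \emph{Gibbs state} with activity $z>0$, inverse temperature $\beta>0$ and drift $u$ if
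\begin{equation}\label{eq:gnz}
\hat\nu(\dd v,\dd\omega)=z\,\Big(\frac{\beta}{2\pi}\Big)^{d/2}\ee^{-\beta|v-u|^2/2-\beta W(\omega)}\,\dd v\,\nu(\dd\omega).
\end{equation}
This is the Georgii--Nguyen--Zessin equation, which is equivalent to the Dobrushin--Lanford--Ruelle equations~\cite{Geo76,NZ79}.

\subsection{Temperedness and Uniform Mixing}

In the following definitions, $\mu$ ranges over $\nu$ and all the measures $\nu_v$. A $\rho$-null set of velocities may be ignored, since we can put $\nu_v=\nu$ on it.

The state $\nu$ is \emph{tempered} if, for every $t$,
\begin{equation}\label{eq:T}
\sup_{\mu}\,\sup_{y}\ \mu\big(K_{B_1(y)}^t\big)<\infty .
\end{equation}
By H\"older's inequality, the same then holds for balls of any fixed radius.

For a measurable function $\Psi$ of two configurations, let
\[
\Delta_{\mu,r,y}(\Psi)=\int\Psi\big(\omega_{B_r},\omega_{B_r(y)}\big)\,\mu(\dd\omega)-\iint\Psi\big(\omega_{B_r},\omega'_{B_r(y)}\big)\,\mu(\dd\omega)\,\nu(\dd\omega').
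\]
The state is \emph{uniformly mixing} if there are an exponent $\gamma_0>1$ and constants $C_r$ such that
\begin{equation}\label{eq:M}
|\Delta_{\mu,r,y}(\Psi)|\leq C_r\,\jb{y}^{-\gamma_0}\sup|\Psi|\qquad\text{for all }\mu,\ r,\ y\text{ and }\Psi .
\end{equation}
Only pairs of balls of a fixed radius are involved, and $C_r$ may grow arbitrarily with $r$.

Finally, $\nu$ is \emph{non-degenerate} if the second factorial moment measure of the positions is absolutely continuous on $\R^{2d}$, and
\begin{equation}\label{eq:beta}
\beta:=\sup\Big\{b\in\R:\int\ee^{b|v|^2/2}\rho(\dd v)<\infty\Big\}<\infty .
\end{equation}
We have $\beta\geq0$, and the value $0$ is not excluded in advance. The three properties, as well as the number $\beta$, are unaffected by boosts.

We fix an exponent $\gamma$ with $1<\gamma<\gamma_0$. Mixing will be used in the following form.

\begin{lemma}\label{lem:mixing}
Let $\nu$ be tempered and uniformly mixing. For every $r$ and $t$ there is a constant $C$ such that $|\Delta_{\mu,r,y}(\Psi)|\leq C\jb{y}^{-\gamma}$ for all $\mu$ and $y$, whenever $|\Psi(\omega,\omega')|\leq K_{B_r}(\omega)^t\,K_{B_r(y)}(\omega')^t$.
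\end{lemma}
\begin{proof}
Write $\Delta_{\mu,r,y}(\Psi)=\int\Psi\,\dd(P_1-P_2)$, where $P_1$ and $P_2$ are the two probability measures in its definition. Let $p=\gamma_0/\gamma$, with conjugate exponent $p'$. By H\"older's inequality,
\[
|\Delta_{\mu,r,y}(\Psi)|\leq\|P_1-P_2\|^{1/p}\Big(\int|\Psi|^{p'}\,\dd(P_1+P_2)\Big)^{1/p'} .
\]
The total variation norm is at most $C_r\jb{y}^{-\gamma_0}$ by~\eqref{eq:M}, and the last factor is bounded by~\eqref{eq:T}.
\end{proof}

Uniform mixing follows from a classical condition that does not mention Palm measures. We call $\nu$ \emph{$\varphi$-mixing with exponent $\gamma_0$} if
\[
|\nu(\mathcal E\mid\mathcal F)-\nu(\mathcal E)|\leq C_r\jb{y}^{-\gamma_0}
\]
for every event $\mathcal F$ of positive probability with base $B_r$ and every event $\mathcal E$ with base $B_r(y)$.

\begin{proposition}\label{prop:phi}
A state that is $\varphi$-mixing with an exponent $\gamma_0>1$ is uniformly mixing.
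\end{proposition}
\begin{proof}
The $\sigma$-algebras involved are countably generated. Hence, almost surely, the conditional law of $\omega_{B_r(y)}$ given $\omega_{B_r}$ is within $2C_r\jb{y}^{-\gamma_0}$ of its unconditional law in total variation norm. This gives~\eqref{eq:M} for $\mu=\nu$.

For the Palm measures we may assume $|y|>2r+2$. Let $|\Psi|\leq1$, let $U\subseteq\R^d$ be a Borel set, and consider
\[
\sum_{q_j\in B_1,\ v_j\in U}\Psi\Big(\big(\theta_{q_j}(\omega\setminus x_j)\big)_{B_r},\ (\theta_{q_j}\omega)_{B_r(y)}\Big).
\]
Condition on $\omega_{B_{r+1}}$. This fixes the terms of the sum and their first arguments. Each second argument is then a function of $\omega_{B_{r+1}(y)}$, whose unconditional law is that of $\omega_{B_r(y)}$. By~\eqref{eq:campbell},
\[
\Big|\int_U\Delta_{\nu_v,r,y}(\Psi)\,\rho(\dd v)\Big|\leq2C_{r+1}\jb{y}^{-\gamma_0}\rho(U).
\]
Letting $\Psi$ range over a countable family that determines the total variation norm, we obtain~\eqref{eq:M} for almost every $v$, all integers $r$ and all $y\in\Z^d$. The general case follows by enlarging the balls.
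\end{proof}

\begin{example}[Equilibrium]
In a Gibbs state, $\nu_v$ is proportional to $\ee^{-\beta W}\nu$ and does not depend on $v$. Such a state is therefore tempered and non-degenerate. If it satisfies~\eqref{eq:M} for $\mu=\nu$, then the proof of Lemma~\ref{lem:mixing} shows that it is uniformly mixing, with a slightly smaller exponent. Thus, the uniformity in $v$ is automatic in equilibrium. For a stable potential, the Gibbs states at low activity have exponentially decaying correlations and meet all our hypotheses (see~\cite{Rue69}, Chapter~4).
\exend
\end{example}

\section{Fast Particles}
\label{sec:fast}

In this section and in Section~\ref{sec:tubes}, $\nu$ is a tempered, uniformly mixing, non-degenerate stationary state, and $\beta$ is given by~\eqref{eq:beta}.

\subsection{The Gas Seen from a Particle}

Consider a particle with velocity $v$ at the origin, surrounded by the configuration $\omega$. We call it the \emph{probe}. Define
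\[
E=\tfrac12|v|^2+W,\qquad F=\sum_j\nabla V(q_j),\qquad J=\sum_jv_j\cdot\nabla V(q_j),\qquad D=\sum_j\nabla V(q_j)\cdot\partial_{v_j}.
\]
Here, $E$ is the energy of the probe and $F$ is the force on it, while $-D$ describes the force that it exerts on the gas. In the frame attached to the probe, functions $G(v,\omega)$ evolve under the derivation
\[
\hat LG=F\cdot\partial_vG-v\cdot\sum_j\partial_{q_j}G+LG-DG .
\]
A direct computation gives, for $A\in\cA$,
\begin{equation}\label{eq:formulas}
\hat LE=J,\qquad\qquad \hat LA_y=v\cdot\nabla_yA_y+(LA)_y-DA_y .
\end{equation}
The first identity is essential. Although $\hat L$ has terms of order $|v|$, they cancel in $\hat LE$.

Let us call $G$ \emph{admissible} if it vanishes for large $|v|$, has a base that does not depend on $v$, and is smooth jointly in $v$ and the particles, with derivatives bounded as in the definition of $\cA$.

\begin{lemma}\label{lem:tagged}
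If $G$ is admissible, then $\hat\nu(\hat LG)=0$.
\end{lemma}
\begin{proof}
Take $\kappa\in C_c^\infty(\R^d)$ with integral $1$. The function $A=\sum_j\kappa(q_j)\,G(v_j,\theta_{q_j}(\omega\setminus x_j))$ belongs to $\cA$. Since $\nabla V$ is odd,
\[
LA=\sum_j\big[(v_j\cdot\nabla\kappa(q_j))\,G+\kappa(q_j)\,\hat LG\big]\big(v_j,\theta_{q_j}(\omega\setminus x_j)\big).
\]
Now apply~\eqref{eq:stationary} and~\eqref{eq:campbell}, and use $\int\nabla\kappa=0$.
\end{proof}

\subsection{Reweighting by Energy}

We select fast probes by weighting $\hat\nu$ with a function of $E$ that grows at the critical rate $\beta$ for a long time and is then slightly damped.

\begin{lemma}\label{lem:weights}
For every $0<\eps<1$, there is a smooth function $f_\eps:\R\to(0,\infty)$ such that
\begin{enumerate}
\item[\rm a)] $|f_\eps'/f_\eps-\beta|\leq\eps$, and each derivative of $f_\eps$ is bounded by a multiple of $f_\eps$;
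\item[\rm b)] $m_\eps=f_\eps(E)\,\hat\nu$ is a probability measure;
\item[\rm c)] the law $\pi_\eps$ of $v$ under $m_\eps$ has finite moments of all orders, and $\pi_\eps(|v|\leq1/\eps)\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each real $b$, temperedness and Jensen's inequality bound $\nu_v(\ee^{bW})$ above and below by positive constants, uniformly in $v$. Hence, $\hat\nu(\ee^{bE})$ is infinite if $b>\beta$, whereas $\hat\nu(\jb{v}^k\ee^{bE})$ is finite for all $k$ if $b<\beta$. For $T>0$, put
\[
f^T(s)=\exp\big(\beta s+\eps T-\eps\jb{s-T}\big).
\]
This function satisfies~(a). Since $f^T(s)\leq\ee^{2\eps T}\ee^{(\beta-\eps)s}$, the measure $f^T(E)\hat\nu$ is finite and has all moments in $v$. Moreover, $f^T(s)\leq\ee^{(\beta+\eps)s}$, and $f^T(s)\to\ee^{(\beta+\eps)s}$ as $T\to\infty$. So the mass of $\{|v|\leq1/\eps\}$ stays bounded, while the total mass tends to infinity by Fatou's lemma. We take $T$ large and normalize.
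\end{proof}

Let $m_{\eps,v}$ denote the conditional law of $\omega$ given $v$ under $m_\eps$. Its density with respect to $\nu_v$ is
\begin{equation}\label{eq:density}
h_{\eps,v}=\frac{f_\eps(|v|^2/2+W)}{\nu_v\big(f_\eps(|v|^2/2+W)\big)}\ \leq\ \frac{\ee^{(\beta+1)|W|}}{\nu_v(\ee^{-(\beta+1)|W|})}\ \leq\ C\,\ee^{(\beta+1)|W|}.
\end{equation}
Thus $h_{\eps,v}$ is moderate, with base $B_{r_0}$, uniformly in $\eps$ and $v$. Temperedness and Lemma~\ref{lem:mixing} now give
\begin{equation}\label{eq:uniform}
m_{\eps,v}\big(K_{B_r(y)}^t\big)\leq C,\qquad\qquad \big|m_{\eps,v}(Y\bar A_y)\big|\leq C\jb{y}^{-\gamma},
\end{equation}
for all moderate $Y$ and $A$. The constants depend on $r$ and $t$, and on the bases and bounds of $Y$ and $A$, but not on $\eps$, $v$ or $y$. We write $\beta_\eps=(f'_\eps/f_\eps)(E)$, so that $|\beta_\eps-\beta|\leq\eps$.

\begin{lemma}\label{lem:weighted}
Suppose that $\zeta(v)G$ is admissible for every $\zeta\in C_c^\infty(\R^d)$, and that $(1+|F|+|J|)\,|G|$ and $\hat LG$ are $m_\eps$-integrable. Then
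\[
m_\eps\big(\hat LG+\beta_\eps JG\big)=0 .
\]
\end{lemma}
\begin{proof}
Let $\zeta\in C_c^\infty(\R^d)$ be equal to $1$ near the origin. The function $\zeta(v/R)f_\eps(E)G$ is admissible. By Lemma~\ref{lem:tagged} and~\eqref{eq:formulas},
\[
m_\eps\Big(\zeta(v/R)\big(\hat LG+\beta_\eps JG\big)+R^{-1}\big(F\cdot\nabla\zeta(v/R)\big)\,G\Big)=0 .
\]
Let $R\to\infty$.
\end{proof}

\subsection{The High-velocity Limit}

We use $e=e(v)=v/\jb{v}$ as a smooth substitute for the direction of the probe. By Lemma~\ref{lem:weights}(c), there is a sequence $\eps\to0$ along which the law of $e$ under $\pi_\eps$ converges weakly to a probability measure $\sigma$ on the unit sphere. All limits in $\eps$ are taken along this sequence.

To leading order in $1/|v|$, the probe crosses a frozen gas. It then sees nothing but the state $\nu$.

\begin{proposition}\label{prop:first}
For every continuous function $a$ on $B_1$ and every $A\in\cA$,
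\[
m_\eps\big(a(e)\,A\big)\to\sigma(a)\,\nu(A).
\]
\end{proposition}
\begin{proof}
By~\eqref{eq:uniform}, we may assume that $a$ is smooth on $\R^d$. Fix $S>0$, and apply Lemma~\ref{lem:weighted} to
\[
G=\frac{a(e)}{\jb{v}}\int_0^SA_{se}\,\dd s .
\]
The term $v\cdot\nabla_y$ in~\eqref{eq:formulas} contributes $a(e)(A_{Se}-A)$ to $\hat LG$. All the other terms of $\hat LG+\beta_\eps JG$ are bounded by $\jb{v}^{-1}$ times a moderate function that does not depend on $v$ or $\eps$. Therefore, $m_\eps(a(e)(A_{Se}-A))\to0$. Together with~\eqref{eq:uniform}, this gives
\[
\limsup\big|m_\eps(a(e)\bar A)\big|=\limsup\big|m_\eps(a(e)\bar A_{Se})\big|\leq C\jb{S}^{-\gamma},
\]
where $C$ does not depend on $S$. Let $S\to\infty$.
\end{proof}

To reach the next order, we integrate the observable along the whole line of flight. The terms of order $|v|$ then disappear, and what remains is a constraint on $\nu$ itself.

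\begin{proposition}\label{prop:second}
Let $e\in\supp\sigma$, $\eta\in C_c^\infty(\R^d)$ and $A\in\cA$. Then
\begin{equation}\label{eq:line}
\int_{\R^d}\eta\big(y-(y\cdot e)e\big)\ \nu\big(DA_y-\beta J\bar A_y\big)\,\dd y=0,
\end{equation}
and the integral converges absolutely.
\end{proposition}
\begin{proof}
Let $\supp\eta\subseteq B_r$, and let $\mathcal T_v$ be the set of points within distance $r$ of $\R v$. Since $\gamma>1$,
\begin{equation}\label{eq:tube}
\int_{\mathcal T_v\setminus B_S}\jb{y}^{-\gamma}\,\dd y\leq CS^{1-\gamma}\qquad\text{for all $v$ and all $S\geq1$.}
\end{equation}
We have $DA_y=0$ for large $|y|$, and $|\nu(J\bar A_y)|\leq C\jb{y}^{-\gamma}$ by Lemma~\ref{lem:mixing}. So the integral in~\eqref{eq:line} converges absolutely, uniformly over unit vectors $e$. It defines a continuous function $I(e)$ on the unit sphere.

Choose a smooth function $a$ on $\R^d$, and $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. With $e=e(v)$, set
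\[
\phi(v,y)=a(e)\ \eta\big(y-(y\cdot e)e\big)\ \chi\big(y/\jb{v}\big),\qquad\qquad G=\int\phi(v,y)\,\bar A_y\,\dd y .
\]
The function $\phi(v,\cdot)$ is supported in $\mathcal T_v\cap B_{2\jb{v}}$. Observe that $|\partial_ve|\leq C/\jb{v}$, that $v-(v\cdot e)e=v/\jb{v}^2$, and that $\nabla\chi(y/\jb{v})$ vanishes for $|y|<\jb{v}$. It follows that
\begin{equation}\label{eq:phi}
|\partial_v\phi|+|v\cdot\nabla_y\phi|\leq C\,\jb{y}/\jb{v},
\end{equation}
and the right-hand side is at most $3C$ on the support of $\phi$. By~\eqref{eq:formulas} and an integration by parts in $y$,
\begin{equation}\label{eq:expansion}
\hat LG+\beta_\eps JG=\int\Big[\phi\,\big((LA)_y-DA_y+\beta_\eps J\bar A_y\big)+\big(F\cdot\partial_v\phi-v\cdot\nabla_y\phi\big)\,\bar A_y\Big]\dd y .
\end{equation}
The $m_{\eps,v}$-expectations of $(1+|F|+|J|)|G|$ and $|\hat LG|$ are $O(\jb{v}^d)$, and $\pi_\eps$ has all moments. Hence, Lemma~\ref{lem:weighted} applies, and~\eqref{eq:expansion} has mean zero under $m_\eps$.

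Since $\nu(LA)=0$, the second bound in~\eqref{eq:uniform} applies to $(LA)_y$. It also applies to $Y\bar A_y$ when $Y$ is $1$, $\beta_\eps J$ or a component of $F$. So the $m_{\eps,v}$-expectation of the integrand in~\eqref{eq:expansion} is at most $C\jb{y}^{-\gamma}$ in absolute value, and it vanishes outside $\mathcal T_v$. By~\eqref{eq:tube}, the region $|y|>S$ contributes at most $CS^{1-\gamma}$, uniformly in $\eps$.

In the region $|y|\leq S$, we let $\eps\to0$. The terms containing derivatives of $\phi$ tend to zero by~\eqref{eq:phi}, because $\pi_\eps(1/\jb{v})\to0$. By~\eqref{eq:uniform} and Lemma~\ref{lem:weights}, we may replace $\chi$ by $1$ and $\beta_\eps$ by $\beta$. We then apply Proposition~\ref{prop:first} for each $y$ and use dominated convergence. As $\nu((LA)_y)=0$, the result is
\[
\Big|\int\sigma(\dd e)\,a(e)\int_{B_S}\eta\big(y-(y\cdot e)e\big)\,\nu\big(DA_y-\beta J\bar A_y\big)\,\dd y\Big|\leq CS^{1-\gamma}.
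\]
Letting $S\to\infty$, we find $\sigma(aI)=0$. Since $a$ is arbitrary and $I$ is continuous, $I$ vanishes on $\supp\sigma$.
\end{proof}

\section{Stationary States}
\label{sec:states}

\subsection{From Tubes to Single Particles}
\label{sec:tubes}

Equation~\eqref{eq:line} concerns a simultaneous kick to all the particles in an infinite tube. We now extract from it an identity for a kick to a single particle. The idea is to superpose tubes so as to form a rapidly oscillating profile, centered on that particle. The contributions of the other particles then average out.

Fix $e\in\supp\sigma$, write $y^\perp=y-(y\cdot e)e$, and divide $\R^d$ into the slabs
\[
P_\ell=\{q:\ell\leq q\cdot e<\ell+1\},\qquad\ell\in\Z .
\]
A \emph{tube function} of radius $r$ is a smooth real function $g$ that depends only on $q^\perp$ and vanishes for $|q^\perp|>r$. We also regard it as a function on $e^\perp$. Its gradient has integral zero over each slab. Consequently, for every $p\in\R^d$,
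\begin{equation}\label{eq:zero-mean}
\nu\Big(\sum_{q_j\in P_\ell}\nabla g(q_j-p)\cdot v_j\Big)=0 .
\end{equation}
Choose a radial function $\vartheta\in C_c^\infty(\R^d)$ with integral $1$, and let $U=V*\vartheta$. Denote by $\cG$ the space of tube functions of the form
\begin{equation}\label{eq:G}
g(q)=\int\eta(y^\perp)\,U(q+y)\,\dd y,\qquad\eta\in C_c^\infty(\R^d).
\end{equation}

\begin{lemma}\label{lem:oscillation}
There is a radius $r_1$ with the following property. For every unit vector $n\perp e$, there are functions $g_k\in\cG$ of radius $r_1$ such that $|\nabla g_k|\leq1$, $\nabla g_k(0)=n$, and
\[
\int_{e^\perp}\nabla g_k\cdot\psi\to0\qquad\text{for every integrable vector field $\psi$ on $e^\perp$.}
\]
\end{lemma}
\begin{proof}
On $e^\perp$, the elements of $\cG$ are the convolutions of the radial function $w(b)=\int U(b+se)\,\dd s$ with smooth functions of compact support. In particular, $\cG$ is invariant under the Euclidean motions of $e^\perp$. The Fourier transform of $U$ is radial, real-analytic and not identically zero. Its restriction to $e^\perp$, which is the Fourier transform of $w$, is therefore non-zero almost everywhere. So convolution with $w$ is injective. Hence, for some $r_1$, the elements of $\cG$ of radius $r_1/2$ form a space of infinite dimension.

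Let $\psi_1,\psi_2,\ldots$ be dense among the integrable vector fields. For each $k$, that space contains a function $\tilde g_k$ with $\max|\nabla\tilde g_k|=1$ and $\int\nabla\tilde g_k\cdot\psi_l=0$ for all $l\leq k$. Then $\int\nabla\tilde g_k\cdot\psi\to0$, uniformly for $\psi$ in compact subsets of $L^1$. Translate $\tilde g_k$ so that a point at which $|\nabla\tilde g_k|=1$ moves to the origin, and apply an orthogonal map of $e^\perp$ that turns the gradient there into $n$. Call the result $g_k$. The motions used lie in a compact set, so their action on a given $\psi$ stays in a compact subset of $L^1$. The claim follows.
\end{proof}

Given a real $A\in\cA$ and a real $\kappa\in C_c^\infty(\R^d)$, we associate to each tube function $g$ the numbers
\[
Q_\ell(g)=\nu\Big(\sum_l\kappa(q_l)\sum_{q_j\in P_\ell}\nabla g(q_j-q_l)\cdot\big(\partial_{v_j}A-\beta v_jA\big)\Big).
\]
The terms with $j=l$ are included.

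\begin{lemma}\label{lem:slabs}
\leavevmode
\begin{enumerate}
\item[\rm a)] For every $r$ there is a constant $C$ such that $|Q_\ell(g)|\leq C\jb{\ell}^{-\gamma}\max|\nabla g|$ for all $\ell$ and all tube functions $g$ of radius $r$.
\item[\rm b)] If $g\in\cG$, then $\sum_\ell Q_\ell(g)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) For bounded $\ell$, this is a moment bound. For large $|\ell|$, we have $\partial_{v_j}A=0$ whenever $q_j\in P_\ell$. The expression under the expectation is then a function $\Psi(\omega_{B_R},\omega_{B_R(\ell e)})$ of the kind allowed in Lemma~\ref{lem:mixing}, up to a multiple of $\max|\nabla g|$. The radius $R$ does not depend on $\ell$ or $g$. If the first argument is fixed and the second is distributed according to $\nu$, the mean of $\Psi$ is zero by~\eqref{eq:zero-mean}. Lemma~\ref{lem:mixing} gives the bound.

b) Let $g$ be given by~\eqref{eq:G}, and put $g_0(q)=\int\eta(y^\perp)V(q+y)\,\dd y$, so that $g=g_0*\vartheta$. Let $H\in\cA$. By translation invariance, $\nu(DH_y-\beta J\bar H_y)=\sum_\ell c_\ell(y)$, where
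\[
c_\ell(y)=\nu\Big(\sum_{q_j\in P_\ell}\nabla V(q_j+y)\cdot\big(\partial_{v_j}H-\beta v_j\bar H\big)\Big).
\]
This vanishes unless $|y\cdot e+\ell|\leq r_0+1$. By Lemma~\ref{lem:mixing}, it is $O(\jb{\ell}^{-\gamma})$, uniformly for $y^\perp\in\supp\eta$. We may therefore integrate term by term in~\eqref{eq:line}. The same can be done with any translate of $\eta$. Using~\eqref{eq:zero-mean} to replace $\bar H$ by $H$, we obtain
\begin{equation}\label{eq:slab-sum}
\sum_\ell\nu\Big(\sum_{q_j\in P_\ell}\nabla g_0(q_j-p)\cdot\big(\partial_{v_j}H-\beta v_jH\big)\Big)=0\qquad\text{for every }p\in\R^d .
\end{equation}
Now take $H=A\sum_l\kappa(q_l)\,\vartheta(p-q_l)$. This vanishes for $p$ outside a bounded set, and the $\ell$th term of~\eqref{eq:slab-sum} is $O(\jb{\ell}^{-\gamma})$, uniformly in $p$. Integrating over $p$, and using
\[
\int\nabla g_0(q_j-p)\,\vartheta(p-q_l)\,\dd p=\nabla g(q_j-q_l),
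\]
we get $\sum_\ell Q_\ell(g)=0$.
\end{proof}

\begin{proposition}\label{prop:transverse}
Let $e\in\supp\sigma$. For all $n\perp e$, $\kappa\in C_c^\infty(\R^d)$ and $A\in\cA$,
\begin{equation}\label{eq:transverse}
\nu\Big(\sum_j\kappa(q_j)\ n\cdot\big(\partial_{v_j}A-\beta v_jA\big)\Big)=0 .
\end{equation}
Moreover, $\beta>0$, and the mean velocity $u$ is a multiple of $e$.
\end{proposition}
\begin{proof}
We may assume that $|n|=1$ and that $A$ and $\kappa$ are real. Let $g_k$ be the functions of Lemma~\ref{lem:oscillation}. Since $\nabla g_k(0)=n$, the terms with $j=l$ in $Q_\ell(g_k)$ add up to the part of the left-hand side of~\eqref{eq:transverse} that comes from $q_j\in P_\ell$.

The terms with $j\neq l$ can be written as the integral of $\nabla g_k$ against a finite vector-valued measure on $e^\perp\cap B_{r_1}$, which does not depend on $k$. If $Z\subseteq e^\perp$ is a null set, then $\{(q,q'):(q-q')^\perp\in Z\}$ is a null set in $\R^{2d}$. By non-degeneracy, almost surely no pair of distinct particles lies in it. The measure is therefore absolutely continuous, and these terms tend to zero as $k\to\infty$. By Lemma~\ref{lem:slabs}(a), we can pass to the limit in $\sum_\ell Q_\ell(g_k)=0$. This proves~\eqref{eq:transverse}.

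A unit vector $n\perp e$ exists because $d\geq2$. For $A=\sum_j\kappa(q_j)\,n\cdot v_j$, Equation~\eqref{eq:transverse} reads $\nu(\sum_j\kappa(q_j)^2)=\beta\,\nu(A^2)$. Hence $\beta>0$. The choice $A=1$ then gives $n\cdot u=0$ for every $n\perp e$.
\end{proof}

\subsection{Identification of the State}

So far, we have no control over the direction $e$. Galilean invariance allows us to prescribe it.

\begin{theorem}\label{thm:main}
Let $d\geq2$, and let $V\in C_c^\infty(\R^d)$ be radial and not identically zero. Every stationary state that is tempered, uniformly mixing and non-degenerate is a Gibbs state for $V$. Its drift is the mean velocity, and its inverse temperature is the number $\beta$ in~\eqref{eq:beta}.
\end{theorem}
\begin{proof}
After a boost, we may assume that $u=0$. We first identify the velocities and then the positions.

Given $n\in\R^d$, choose a unit vector $e_0\perp n$, and let $\nu'$ be obtained from $\nu$ by adding $e_0$ to all velocities. This state satisfies the same hypotheses with the same $\beta$, and its mean velocity is $e_0$. By the last assertion of Proposition~\ref{prop:transverse}, the measure $\sigma$ constructed from $\nu'$ is supported on $\{e_0,-e_0\}$. So~\eqref{eq:transverse} holds for $\nu'$ and $n$. Since $n\cdot e_0=0$, it also holds for $\nu$ and $n$. As $n$ was arbitrary, we have
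\begin{equation}\label{eq:stein}
\nu\Big(\sum_jg(q_j)\cdot\big(\partial_{v_j}A-\beta v_jA\big)\Big)=0
\end{equation}
for every $A\in\cA$ and every smooth vector field $g$ of compact support. We also know that $\beta>0$.

Equation~\eqref{eq:stein} is the Gaussian integration by parts formula. For real $g$ and real $\kappa\in C_c^\infty(\R^d)$, let
\[
X=\sum_jg(q_j)\cdot v_j,\qquad Z=\sum_j|g(q_j)|^2,\qquad Y=\exp\Big(\ii\sum_j\kappa(q_j)\Big).
\]
The function $A^t=Y\exp(\ii tX+t^2Z/2\beta)$ is in $\cA$, and~\eqref{eq:stein} gives $\ii t\,\nu(ZA^t)=\beta\,\nu(XA^t)$. Hence,
\[
\frac{\dd}{\dd t}\,\nu(A^t)=\nu\big((\ii X+tZ/\beta)A^t\big)=0,
\]
and so $\nu(Y\ee^{\ii X+Z/2\beta})=\nu(Y)$. The functions $Y$ are closed under multiplication and generate the $\sigma$-algebra of the positions. Therefore, the conditional expectation of $\ee^{\ii X}$ given the positions is $\ee^{-Z/2\beta}$. By non-degeneracy, the positions are almost surely distinct. Letting $g$ range over a countable family that is uniformly dense among the fields supported in each ball, we conclude that, given the positions, the velocities are independent centered Gaussian vectors with covariance $\beta^{-1}$ times the identity.

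It follows that $\rho$ is Maxwellian, and that $\nu_v$ is equal to one and the same measure $\nu_*$ for almost every $v$. By Lemma~\ref{lem:weights}(a),
\[
\ee^{\beta W-\eps|W|}\leq\frac{f_\eps(|v|^2/2+W)}{f_\eps(|v|^2/2)}\leq\ee^{\beta W+\eps|W|}.
\]
Thus, by~\eqref{eq:density}, the density $h_{\eps,v}$ converges to $\ee^{\beta W}/\nu_*(\ee^{\beta W})$ in $L^1(\nu_*)$, uniformly in $v$. Comparing with Proposition~\ref{prop:first} for $a=1$, we find
\[
\nu(A)=\frac{\nu_*(\ee^{\beta W}A)}{\nu_*(\ee^{\beta W})}\qquad\text{for every bounded }A\in\cA .
\]
Such functions determine a measure on configurations. Hence $\nu_*$ is a positive multiple of $\ee^{-\beta W}\nu$, which is~\eqref{eq:gnz}.
\end{proof}

Combining the theorem with Proposition~\ref{prop:phi}, we get a statement in terms of a standard mixing condition.

\begin{corollary}
A tempered, non-degenerate stationary state that is $\varphi$-mixing with an exponent greater than $1$ is a Gibbs state.
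\end{corollary}

In other words, a tempered, non-degenerate stationary state out of equilibrium must have long-range correlations, at least as seen from some of its particles. This applies, for instance, to any such state whose velocity distribution is not Maxwellian.

\subsection{The BBGKY Hierarchy}

Suppose that a state has correlation functions $\rho_n(x_1,\ldots,x_n)$, that is, densities of its factorial moment measures. We write $\rho_1(q,v)=\rho(v)$. The stationary BBGKY hierarchy is the system
\begin{equation}\label{eq:bbgky}
\sum_{j=1}^n\Big(v_j\cdot\partial_{q_j}-\sum_{l\leq n,\ l\neq j}\nabla V(q_j-q_l)\cdot\partial_{v_j}\Big)\rho_n=\sum_{j=1}^n\int\nabla V(q_j-q_{n+1})\cdot\partial_{v_j}\rho_{n+1}\,\dd x_{n+1}
\end{equation}
for $n\geq1$, understood in the sense of distributions. Bogoliubov's condition concerns the normalized correlations $\Gamma_n$, defined by $\rho_n=\Gamma_n\prod_j\rho(v_j)$ and $\Gamma_0=\Gamma_1=1$. Under the Maxwellian ansatz, $\rho$ is Gaussian and $\Gamma_n$ does not depend on the velocities. Both requirements can be dropped.

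\begin{corollary}\label{cor:bbgky}
Let $d$ and $V$ be as in Theorem~\ref{thm:main}, and let $\nu$ be a state whose correlation functions satisfy~\eqref{eq:bbgky}. Suppose that $\int\ee^{b|v|^2}\rho(v)\,\dd v=\infty$ for some $b$. Suppose also that, for some $\lambda\geq1$ and $\gamma_0>1$,
\[
\Gamma_n\leq\lambda^n\qquad\text{and}\qquad\big|\Gamma_{n+m}(\xi,\xi')-\Gamma_n(\xi)\,\Gamma_m(\xi')\big|\leq\lambda^{n+m}\jb{\operatorname{dist}(\xi,\xi')}^{-\gamma_0}
\]
for all groups $\xi$ and $\xi'$ of $n$ and $m$ particles, where the distance refers to the positions. Then $\nu$ is a Gibbs state.
\end{corollary}
\begin{proof}
We verify the hypotheses of Theorem~\ref{thm:main}. Non-degeneracy is immediate. The correlation functions of $\nu_v$ are $\Gamma_{n+1}((0,v),\cdot)\prod_j\rho(v_j)$. Expanding the product in $K$, we get, for $\mu=\nu$ and for $\mu=\nu_v$,
\[
\mu\big(K_{B_1(y)}^t\big)\leq\lambda\exp\Big(\lambda\,|B_1|\int(2+|v|)^t\rho(v)\,\dd v\Big).
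\]
The integral is finite because $\nu$ is a state. So $\nu$ is tempered.

Every local function has the expansion
\[
A(\omega)=\sum_{\xi\subseteq\omega}A^\flat(\xi),\qquad\text{where}\qquad A^\flat(\xi)=\sum_{\xi'\subseteq\xi}(-1)^{|\xi\setminus\xi'|}A(\xi').
\]
The coefficient $A^\flat(\xi)$ vanishes unless all the particles of $\xi$ are in the base of $A$. Let $|\Psi|\leq1$, and expand $\Psi$ in this way in both arguments. The coefficient of a group of $n$ and a group of $m$ particles is at most $2^{n+m}$ in absolute value. Hence, for $|y|>2r$,
\[
|\Delta_{\mu,r,y}(\Psi)|\leq\lambda\,\jb{|y|-2r}^{-\gamma_0}\sum_{n,m\geq0}\frac{\big(2\lambda\,|B_r|\int\rho\big)^{n+m}}{n!\,m!}.
\]
So $\nu$ is uniformly mixing.

Finally, let $A\in\cA$, and let $A^{(n)}$ be the part of its expansion with $|\xi|=n$. On $n$ particles, $A^\flat$ is smooth, has compact support in the positions, and grows polynomially in the velocities together with its first derivatives. After cutting off large velocities and removing the cutoff by dominated convergence, we may use it as a test function in~\eqref{eq:bbgky}. This gives $\nu(LA^{(n)})=0$. Since $\sum_{\xi\subseteq\omega_\Lambda}2^{|\xi|}\leq K_\Lambda^2$, the function $\sum_n|LA^{(n)}|$ is moderate. Summing over $n$, we obtain $\nu(LA)=0$.
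\end{proof}

\subsection{The Role of the Hypotheses}

\begin{example}[Ideal gas]
If $V=0$, a Poisson field of particles with independent velocities is stationary, whatever the distribution of the velocities. If that distribution has all moments and satisfies~\eqref{eq:beta}, the state is tempered, uniformly mixing and non-degenerate. The three hypotheses thus do not by themselves favor the Maxwellian. The interaction enters the proof through the injectivity used in Lemma~\ref{lem:oscillation}.
\exend
\end{example}

\begin{example}[Frozen gas]\label{ex:frozen}
From a Poisson field, delete every point that has another point within distance $2r_0$, and place a particle at rest at each remaining point. No force acts, so the state is stationary. It is tempered and has a finite range of dependence, and its pair correlation is absolutely continuous. It violates only condition~\eqref{eq:beta}, and it is not a Gibbs state.
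\exend
\end{example}

\begin{example}[Lanes]
Take a periodic family of parallel slabs, separated by gaps wider than $r_0$, and translate it uniformly at random. Fill the slabs with independent copies of the point field of Example~\ref{ex:frozen}. For each slab, independently, choose a standard Gaussian vector parallel to it, and give this velocity to all its particles. The resulting state is stationary and non-degenerate, but it is not a mixture of Gibbs states. Here, the velocity of one particle determines that of particles arbitrarily far away, and both~\eqref{eq:T} and~\eqref{eq:M} fail.
\exend
\end{example}

Example~\ref{ex:frozen} shows that fast particles must be present. It does not show that they must be as frequent as~\eqref{eq:beta} demands.

\begin{question}
Does Theorem~\ref{thm:main} remain true if~\eqref{eq:beta} is replaced by the assumption that the velocities are unbounded?
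\end{question}

The wake of a probe has amplitude of order $1/|v|$, and it extends over a length of order $|v|$ after one unit of time. Correlations of size $1/|y|$ could hide such a wake, so the exponent $1$ appears to be the limit of the present method. The uniformity in the velocity is a different matter.

\begin{question}
Is it enough to assume~\eqref{eq:M} only for $\mu=\nu$, if the decay is exponential?
\end{question}

\section{Conclusions}

For smooth finite-range interactions in two or more dimensions, stationarity and uniform decay of correlations single out the Gibbs states among the tempered, non-degenerate ones. The argument uses neither entropy nor any long-time property of the flow. The temperature enters as the decay rate of the high-energy tail, and the particles in that tail impose it on the rest of the gas.

Two limitations should be kept in mind. First, we need the probe to interact weakly with the gas, which excludes hard cores and strongly singular potentials. Second, the states that arise in the relative entropy approach to hydrodynamics are only known to have finite entropy per unit volume. They are not known to decompose into uniformly mixing states, so Theorem~\ref{thm:main} does not by itself yield the Euler equations. It does show that a tempered, non-degenerate stationary state that is not Gibbsian must fail to mix uniformly at every rate $|y|^{-\gamma}$ with $\gamma>1$.

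\end{document}
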